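\documentclass{article}

\title{The optimal rate of convergence for sums of twisted random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Da}{\mathcal{D}}
\newcommand{\Ea}{\mathcal{E}}
\newcommand{\Ga}{\mathcal{G}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Qa}{\mathcal{Q}}
\newcommand{\Ua}{\mathcal{U}}
\newcommand{\Wa}{\mathcal{W}}
\newcommand{\YY}{\mathbf{Y}}
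\newcommand{\dTV}{d_{\mathrm{TV}}}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
Let $\alpha$ be a Steinhaus random multiplicative function, and let $f$ be a multiplicative function for which $|f(p)|^2$ has mean $\theta\in(0,1)$. Gorodetsky and Wong proved that the normalised sum $\sum_{n\le x}\alpha(n)f(n)$ converges in law to a Gaussian with random variance. Assuming a prime number theorem with error term for $|f|^2$, we show that the convergence holds in total variation and we find its rate. The rate is $(\log x)^{2\theta-1}$ for $\theta<\frac13$ and $(\log x)^{-(1-\theta)^2/(4\theta)}(\log\log x)^{-3/2}$ for $\theta>\frac13$. Our bound is optimal for every $\theta$ except $\theta=\frac14$, where the convergence is strictly faster. For sums of two squares the optimal rate is $(\log x)^{-1/8}(\log\log x)^{-3/2}$.
\end{abstract}

\section{Introduction}
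A Steinhaus random multiplicative function is a completely multiplicative $\alpha\colon\NN\to\CC$ whose values at the primes are independent and uniform on the unit circle. For a deterministic multiplicative function $f$, put
\[ S_x:=\Big(\sum_{n\le x}|f(n)|^2\Big)^{-1/2}\sum_{n\le x}\alpha(n)f(n),\qquad A(s):=\sum_{n\ge1}\frac{\alpha(n)f(n)}{n^s}.\]
Suppose $|f(p)|^2$ has mean $\theta$ over the primes. Under mild conditions, Gorodetsky and Wong showed that
\begin{equation}\label{eq:GW}
S_x\xrightarrow[x\to\infty]{d}\sqrt{V_\infty}\,G,\qquad V_\infty:=\frac1{2\pi}\int_\RR\frac{m_\infty(ds)}{|\frac12+is|^2},
\end{equation}
first for $\theta<\frac12$ \cite[Theorem 1.1]{GW1} and then for all $\theta\in(0,1)$ \cite[Theorem 1.3]{GW2}. Here $G$ is a standard complex Gaussian independent of $\alpha$, and $m_\infty$ is the multiplicative chaos measure
\begin{equation}\label{eq:chaos}
m_\infty=\lim_{\sigma\to\frac12^+}m_\sigma,\qquad m_\sigma(ds):=\frac{|A(\sigma+is)|^2}{\EE[|A(\sigma+is)|^2]}\,ds.
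\end{equation}
The limit means that integrals of continuous functions over compact intervals converge in $L^1$ \cite[Theorem 1.1]{GW2}.

We determine the rate of convergence in \eqref{eq:GW}. Define
\[ r_\theta(L):=\begin{cases}L^{-(1-2\theta)}&\text{if }0<\theta<\frac13,\\ L^{-1/3}(\log L)^{-1/2}&\text{if }\theta=\frac13,\\ L^{-(1-\theta)^2/(4\theta)}(\log L)^{-3/2}&\text{if }\frac13<\theta<1,\end{cases}\]
and write $\dTV(Z,Z'):=\sup_E|\PP(Z\in E)-\PP(Z'\in E)|$, the supremum being over Borel sets.

\begin{thm}\label{thm:main}
Let $\theta\in(0,1)$ and let $f$ be a multiplicative function with the following properties.
\begin{itemize}
\item[(a)] For every $D>0$ we have $\sum_{p\le t}|f(p)|^2\log p=\theta t+O_D(t/\log^Dt)$.
\item[(b)] For some $c>0$ we have $|f(p^k)|^2=O(2^{k(1-c)})$, uniformly in $k\ge1$ and primes $p$.
\end{itemize}
Then, as $x\to\infty$,
\begin{equation}\label{eq:main}
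\dTV\big(S_x,\sqrt{V_\infty}\,G\big)\ll r_\theta(\log x).
\end{equation}
\end{thm}

The next theorem says that \eqref{eq:main} is optimal if and only if $\theta\ne\frac14$. Its lower bounds hold for every admissible $f$, and for the smaller quantity
\[ d(x):=\sup_{t>0}\big|\PP(|S_x|\le t)-\PP(|\sqrt{V_\infty}\,G|\le t)\big|.\]

\begin{thm}\label{thm:sharp}
Let $\theta$ and $f$ be as in Theorem \ref{thm:main}.
\begin{itemize}
\item[(i)] If $\theta<\frac13$ and $\theta\ne\frac14$, then $d(x)\gg r_\theta(\log x)$ for all large $x$.
\item[(ii)] If $\theta=\frac14$, then $\dTV(S_x,\sqrt{V_\infty}\,G)\ll(\log x)^{-1/2-\delta}$ for some $\delta>0$.
\item[(iii)] If $\theta\ge\frac13$, there is $C>1$ such that, for all large $y$, some $x\in[y,y^C]$ satisfies $d(x)\gg r_\theta(\log x)$.
\end{itemize}
\end{thm}

\begin{rem}
Conditions (a) and (b) are stronger than those of \cite{GW1,GW2}, where no rate is sought. For a given $f$ the proof uses (a) with only one, sufficiently large, value of $D$.
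\end{rem}

We also obtain results on moments. Put $q_*:=(1+\theta)/(2\theta)$, so that $1<q_*<1/\theta$.

\begin{cor}\label{cor:mom}
Let $\theta$ and $f$ be as in Theorem \ref{thm:main}, and fix $0\le q<1/\theta$. Then
\[ \EE[|S_x|^{2q}]=\Gamma(1+q)\EE[V_\infty^q]+o(1).\]
If $q\le2$ and $q<q_*$, the error term is $O(r_\theta(\log x))$.
\end{cor}

The range $q<1/\theta$ is the one predicted in \cite[Conjecture 1.5]{GW1}. The range $q\le1$ was obtained in \cite{GW1,GW2}.

\subsection{Examples and previous works}
The classical error term in the prime number theorem for progressions gives (a) in the following cases.
\begin{itemize}
\item The divisor function $d_z$ with $0<z<1$. Here $\theta=z^2$, so the transition occurs at $z=1/\sqrt3$, and the exceptional case is $d_{1/2}$.
\item The indicator of sums of two squares. Here $\theta=\frac12$ and the rate is $(\log x)^{-1/8}(\log\log x)^{-3/2}$.
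\item The indicator of the integers whose prime factors all lie in a given nonempty proper subset of the reduced residue classes to a fixed modulus.
\end{itemize}
The closest earlier works are \cite{GW1,GW2}, which rest on a martingale central limit theorem and are qualitative. It is suggested in \cite[Section 1.2]{GW1} that the random variance may converge at a polylogarithmic speed. We know of no earlier rate in \eqref{eq:GW} for any $\theta\in(0,1)$. The untwisted sum, for which $\theta=1$, needs a different normalisation \cite{Har}, and its limit law was found in \cite{GW3}. We do not consider it here. Hu, Kim and Kriechbaum \cite{HKK} extended the construction of the chaos measure. Limit theorems for the analogous Gaussian model are due to Najnudel, Paquette, Simm and Vu \cite{NPS,NPSV}. For sums with a Gaussian limit, error bounds were given by Chatterjee and Soundararajan \cite{CS}, using Stein's method, and by Soundararajan and Xu \cite{SX}.

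Our proof uses integration by parts in place of martingales. It follows the Malliavin--Stein method of Nourdin and Peccati \cite{NP1}, which was extended to Gaussian mixtures in \cite{NNP}. The idea of iterating that method to reach an optimal rate appears in \cite{NP2}. Our error term turns out to be a mean overlap. Chataignier and Pain \cite{CP} found the threshold corresponding to $\theta=\frac13$ for the mean overlap of branching Brownian motion, and similar regimes occur in the fusion estimates of Baverez and Wong \cite{BW}. To pass from Euler products to Gaussian fields we use Lindeberg's replacement, one prime at a time. This has been done for fractional moments in \cite{CFG,Leung}.

\subsection{Conjectures}
We do not determine the true order at $\theta=\frac14$. For $\theta\ge\frac13$ we prove the lower bound only along a sequence with bounded gaps in $\log\log x$, and we expect more to be true.
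\begin{conj}
If $\theta\ne\frac14$, then $\dTV(S_x,\sqrt{V_\infty}\,G)/r_\theta(\log x)$ tends to a positive limit.
\end{conj}

\section{Structure of the proofs}
From now on $L=\log x$ is large, $r=r_\theta$, and $\varepsilon>0$ is small. Implied constants may depend on $f$, on $\varepsilon$ and on fixed exponents. We write $\kappa$ for the number with $r(L)=L^{-\kappa+o(1)}$. Since $0<\kappa<1-\theta$, the quantity
\[ \Delta_L:=L^{-1+\theta+\varepsilon}\]
is smaller than $r(L)$ by a power of $L$.

\subsection{The variance and the overlap}
Wirsing's theorem \cite{Wirsing} gives $\sum_{n\le x}|f(n)|^2\sim c_fxL^{\theta-1}$ with $c_f>0$. Put $\tau:=\theta/L$ and
\[ X(u):=e^{-u/2}\sum_{n\le e^u}\alpha(n)f(n),\qquad Y(u):=\frac{X(u)}{\sqrt{c_fL^{\theta-1}}},\qquad C(v):=\tau\int_0^LY(u-v)\overline{Y(u)}\,du.\]
Both $X$ and $Y$ vanish for $u<0$. We work with $S:=Y(L)$, $R:=|S|^2$ and
\[ U:=C(0),\qquad Q:=\tau\int_0^L|C(v)|^2dv,\qquad J:=\tau\int_0^L\overline{Y(L-v)}\,C(v)\,dv,\qquad \Omega:=\frac Q{U^2}.\]
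Up to normalisation, $U$ is the variable $U_x$ of \cite{GW1}. By Cauchy--Schwarz, and because $X(u)=e^{-u/2}$ on $[0,\log2)$,
\begin{equation}\label{eq:basic}
|C(v)|\le U,\qquad\Omega\le\theta,\qquad|J|^2\le UQ,\qquad U\gg L^{-\theta}.
\end{equation}
As functions of $L$, the variables $U$ and $Q$ are absolutely continuous, and direct differentiation gives
\begin{equation}\label{eq:deriv}
L\frac{dU}{dL}=\theta(R-U),\qquad L\frac{dQ}{dL}=2\theta\Re(SJ)-(1+2\theta)Q.
\end{equation}
Let $M(s):=|\tau\int_0^LY(u)e^{-isu}du|^2$ and $\nu(ds):=ds/(2\pi\tau)$. Plancherel's identity gives $C(v)=\int e^{-ivs}M\,d\nu$ for $v\ge0$, and hence
\begin{equation}\label{eq:spec}
U=\int M\,d\nu,\qquad2Q=\int M^2d\nu,\qquad|J|\le\int M^{3/2}d\nu,\qquad\sup M\le\min\big(\theta U,2\sqrt{\theta Q}\big).
\end{equation}
Informally, $\Omega$ is the chance that two frequencies drawn from $M\,d\nu/U$ lie within $1/L$ of each other. We call it the \emph{overlap}.

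\subsection{A class of test functions}\label{sec:test}
A \emph{test function} is a smooth $h\colon[0,\infty)\to\RR$, possibly depending on $L$, whose derivatives of each fixed order are bounded by $(L+R)^{O(1)}$. We say that $h$ has
\begin{itemize}
\item \emph{type $0$} if $|h|\le1$;
\item \emph{type $q$}, where $1<q\le2$ and $q<q_*$, if $|h'(R)|\le(1+R)^{q-1}$ and $|h''(R)|+R|h'''(R)|\le R^{q-2}$.
\end{itemize}
Let $\xi,\xi'$ be independent standard exponential variables. Treating $R\ge0$ and $U>0$ as real variables, define $\bar h(U):=\EE[h(U\xi)]$ and
\begin{equation}\label{eq:ab}
\begin{split}
a(R,U)&:=\frac{\EE[h(R+U\xi)-h(U\xi)]}R=\int_0^1\EE[h'(sR+U\xi)]\,ds,\\
b(R,U)&:=\EE[a_U(R+U\xi',U)]=\int_0^1\EE[\xi h''(sR+sU\xi'+U\xi)]\,ds,
\end{split}
\end{equation}
where subscripts denote partial derivatives. For any $k$, the function $H(R)=\EE[k(R+U\xi)]$ satisfies $H-UH_R=k$. So $a$ and $b$ solve the Stein equations
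\begin{equation}\label{eq:stein}
Ra-U(Ra)_R=h(R)-\bar h(U),\qquad b-Ub_R=a_U.
\end{equation}

Suppose $h$ has type $0$. Differentiating the kernel in $H=U^{-1}\int_0^\infty h(R+w)e^{-w/U}dw$ gives $U^j\partial_U^jH\ll_j1$. Since $H_R=(H-h)/U$, it follows that
\begin{equation}\label{eq:type0}
U^j\bar h^{(j)}(U)\ll_j1,\qquad U^j\partial_U^ja\ll_j\frac1{R+U},\qquad|b|+U|b_U|\ll\frac1{U(R+U)}.
\end{equation}
For every type $q$, including $q=0$, we have
\begin{equation}\label{eq:typeq}
\begin{split}
|a|+R|a_R|+U|a_U|&\ll U^{-1}+(R+U)^{q-1},\\
|b|+(R+U)|b_R|+U|b_U|+|\bar h''|+U|\bar h'''|&\ll U^{q-2}.
\end{split}
\end{equation}
For $q=0$ this follows from \eqref{eq:stein} and \eqref{eq:type0}. For $q>1$ it follows by differentiating the integrals in \eqref{eq:ab}, as $\EE[\xi^{q-2}]<\infty$.

\subsection{Overview of the proof}
There are five steps. Note that $\EE[\bar h(V_\infty)]=\EE[h(|\sqrt{V_\infty}\,G|^2)]$.

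\paragraph{Step 1: moments and normalisation.}
\begin{lem}\label{lem:mom}
We have $\EE[U^k]+\EE[R^k]\ll1$ for $1\le k<1/\theta$. Moreover $\EE[R]=1+O(L^{-1+\varepsilon})$, and $U\to V_\infty$ in probability as $L\to\infty$.
\end{lem}

\paragraph{Step 2: two identities.}
The first compares $S$ with $\sqrt U\,G$, and the second compares $U$ with $V_\infty$.
\begin{proposition}\label{prop:id}
Let $h$ have type $q$, and let $H$ be either $\bar h$ or $U\mapsto U^q$. Then
\begin{align}
\label{eq:id1}\EE[h(R)]-\EE[\bar h(U)]&=\EE\big[2Qb+|J|^2b_U\big]+O(\Delta_L),\\
\label{eq:id2}\EE[H(V_\infty)]-\EE[H(U)]&=\theta\int_L^\infty\EE\big[2QH''(U)+|J|^2H'''(U)\big]\frac{du}u+O(\Delta_L),
\end{align}
where the variables under the integral sign are formed with $u$ in place of $L$.
\end{proposition}

\paragraph{Step 3: the mean overlap.}
\begin{proposition}\label{prop:overlap}
For every real $q$ with $q\le2$ and $q<q_*$,
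\begin{equation}\label{eq:overlap}
\EE[\Omega U^q]\asymp r(L).
\end{equation}
If $\theta<\frac13$, there is $\delta>0$ such that
\begin{equation}\label{eq:small}
\EE[\Omega^2]+\EE[|J|^2U^{-3}]\ll r(L)L^{-\delta}.
\end{equation}
\end{proposition}
By \eqref{eq:basic}, \eqref{eq:typeq} and \eqref{eq:overlap}, the right-hand sides of \eqref{eq:id1} and \eqref{eq:id2} are $O(r(L))$. Hence
\begin{equation}\label{eq:rate}
\EE[h(R)]-\EE[\bar h(V_\infty)]\ll r(L)
\end{equation}
for test functions of any fixed type.

\paragraph{Step 4: the secondary term.}
\begin{proposition}\label{prop:edge}
If $\theta<\frac13$, there is $\delta>0$ such that, for $h$ of type $0$,
\[ \EE[h(R)]-\EE[\bar h(V_\infty)]=\frac{1-4\theta}{1-2\theta}\,\EE[Q\bar h''(U)]+O(r(L)L^{-\delta}).\]
\end{proposition}

\paragraph{Step 5: smoothing.}
\begin{lem}\label{lem:smooth}
For every Borel function $\phi\colon\CC\to[-1,1]$ there is $h$ of type $0$ with
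\[ \big|\EE[\phi(S)]-\EE[h(R)]\big|+\big|\EE[\phi(\sqrt{V_\infty}\,G)]-\EE[\bar h(V_\infty)]\big|\ll\Delta_L.\]
All the bounds are uniform in $\phi$.
\end{lem}

We now deduce the results of the introduction. We have $S_x=S/\sqrt{\EE[R]}$, and $\dTV(tG,G)\ll|t-1|$. So by Lemma \ref{lem:mom} we may work with $S$ in place of $S_x$ throughout.

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:mom}]
The theorem follows from \eqref{eq:rate} and Lemma \ref{lem:smooth}. Lemma \ref{lem:mom} shows that $R^q$ is uniformly integrable for $q<1/\theta$, so the moments converge. For the error term, fix a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Apply the theorem to $R^q\chi(R)$, and apply \eqref{eq:rate} to a constant multiple of $R^q(1-\chi(R))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Part (ii) follows from Proposition \ref{prop:edge} and Lemma \ref{lem:smooth}. For (i), take $h(R)=e^{-R}$ in Proposition \ref{prop:edge}. Then $\bar h''(U)=2(1+U)^{-3}$, and by Cauchy--Schwarz and \eqref{eq:overlap},
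\[ \EE[Q(1+U)^{-3}]\ge\frac{\EE[\Omega]^2}{\EE[\Omega U^{-2}(1+U)^3]}\gg r(L).\]
As $h$ has bounded variation, this gives $d(x)\gg r(L)$.

For (iii), note that $q_*\le2$ and $\theta q_*^2=(1+\theta)^2/(4\theta)\ge4\kappa$. Fix $1<q<q'<q_*$ with $\theta q^2>3\kappa$, and put
\[ N(L):=\EE[QU^{q-2}],\qquad N_1(L):=\int_L^\infty N(u)\frac{du}u.\]
Both are $\asymp r(L)$. Apply \eqref{eq:id1} to $h(R)=(R+L^{-2})^q$, which is a constant multiple of a function of type $q$. By \eqref{eq:ab} we have $b_U\le0$ and $b\le q(q-1)U^{q-2}\EE[\xi^{q-1}]$. Therefore
\[ \EE[R^q]-\Gamma(1+q)\EE[U^q]\le2(q-1)\Gamma(1+q)N(L)+O(\Delta_L).\]
On the other hand, \eqref{eq:id2} with $H=U^q$ and the inequality $|J|^2\le UQ$ give
\[ \EE[V_\infty^q]-\EE[U^q]\ge\theta q^2(q-1)N_1(L)-O(\Delta_L).\]
Together these yield
\begin{equation}\label{eq:gap}
\Gamma(1+q)\EE[V_\infty^q]-\EE[R^q]\ge(q-1)\Gamma(1+q)\big(\theta q^2N_1(L)-2N(L)\big)-O(\Delta_L).
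\end{equation}
Let $L_0=\log y$. If $N>\frac32\kappa N_1$ throughout $[L_0,CL_0]$, then $N_1(CL_0)\le C^{-3\kappa/2}N_1(L_0)$. For a large constant $C$ this contradicts $N_1\asymp r$. So for some $L\in[L_0,CL_0]$ the right-hand side of \eqref{eq:gap} is $\gg r(L)$.

Finally, $R^q(1-\chi(R/T))$ is $O(T^{q-q'})$ times a function of type $q'$. By \eqref{eq:rate} it contributes $O(T^{q-q'}r(L))$ to the left-hand side of \eqref{eq:gap}. If $T$ is a large constant, the function $R^q\chi(R/T)$ must then contribute $\gg r(L)$. It has bounded variation, so $d(x)\gg r(L)$.
\end{proof}

\paragraph{Outline.} Section \ref{sec:ibp} carries out Steps 1, 2, 4 and 5. Section \ref{sec:overlap} carries out Step 3 and does not depend on Section \ref{sec:ibp}. The appendix lists the standard results that we use.

\section{Integration by parts and its consequences}\label{sec:ibp}
\subsection{The basic formula}
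Let $\Ha=\CC\times L^2[0,L]$, and for $v\ge0$ put $\YY_v:=(Y(L-v),Y(\cdot-v))\in\Ha$. Call $F\colon\Ha\to\CC$ \emph{tame} if it is $C^2$ in the real sense and $F$, $dF$, $d^2F$ are bounded at each $\mathbf y$ by $(L+\|\mathbf y\|)^{O(1)}$. We identify $F$ with the random variable $F(\YY_0)$ and define
\[ D_vF:=\frac\partial{\partial w}F(\YY_0+w\YY_v)\Big|_{w=0},\qquad\Da F:=\tau\int_0^L\overline{Y(L-v)}\,D_vF\,dv,\]
where $\partial/\partial w$ is the Wirtinger derivative. Thus $D_v$ is the derivation with $D_vY(u)=Y(u-v)$ and $D_v\overline{Y(u)}=0$. The variables $S,U,Q,J$ are polynomials on $\Ha$. Negative powers of $U$ may also be regarded as tame, since by \eqref{eq:basic} they can be cut off smoothly where $UL^\theta$ is small.

\begin{lem}\label{lem:ibp}
Let $\ell=L^\varepsilon$. There is a random variable $\Ea$ such that, for every tame $F$,
\[ \EE[(\bar S-\bar\Ea)F]=\tau\int_\ell^L\EE\big[\overline{Y(L-v)}\,D_vF\big]dv+O(1/L).\]
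For each $k\in\NN$ we have $\|\Ea\|_{2k}\ll\ell^{O(1)}L^{-1+(k-1)\theta/2}$, where the exponent of $\ell$ does not depend on $\varepsilon$.
\end{lem}
\begin{proof}
A superscript $(p)$ will mean that multiples of $p$ are omitted from the defining sums. Put $y=e^\ell$, $w_p=\alpha(p)f(p)/\sqrt p$ and
\[ \Ea:=S-\frac1L\sum_{y<p\le x}(\log p)\,w_p\,Y^{(p)}(L-\log p).\]
Let $n_0$ be what remains of $n$ after removing the primes $p>y$ that divide $n$ exactly once. Then
\[ \Ea=\frac1{L\sqrt{c_fxL^{\theta-1}}}\sum_{n\le x}\alpha(n)f(n)\big(\log(x/n)+\log n_0\big).\]
Put $g=|f|^2d_k$. By \eqref{eq:mean}, $\sum_{n\le x}g(n)\log^2(x/n)\ll xL^{k\theta-1}$, and $\sum_{m\le x/d}g(m)\ll xL^{k\theta-1}\log(2d)/d$. If $d$ runs over the possible values of $n_0$, we get
\[ \sum_{n\le x}g(n)\log^2n_0\ll xL^{k\theta-1}\sum_d\frac{g(d)\log^3(2d)}d\ll xL^{k\theta-1}\ell^3\sum_d\frac{g(d)}{d^{1-1/\ell}}\ll xL^{k\theta-1}\ell^{O(1)},\]
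by (b) and the Euler product for the last sum. The bound for $\|\Ea\|_{2k}$ now follows from \eqref{eq:hyper}.

By \eqref{eq:hyper}, every fixed moment of $\|\YY_v\|$ and $\|\YY_v^{(p)}\|$ is $\ll L^{O(1)}$. Let $p>y$ and $v=\log p$. By (b),
\[ \YY_0=\YY_0^{(p)}+w_p\YY_v^{(p)}+O(L^{O(1)}/p)\]
in every $L^k(\PP;\Ha)$. Expand $F$ to first order at $\YY_0^{(p)}$. The variable $w_p$ is independent of $Y^{(p)}$, and $\EE[\bar w_p]=\EE[\bar w_p^2]=0$, so only the Wirtinger derivative survives. Replacing $Y^{(p)}$ by $Y$ in that term, we find
\[ \EE\big[\bar w_p\overline{Y^{(p)}(L-v)}\,F\big]=\frac{|f(p)|^2}p\varphi(v)+O\big(L^{O(1)}p^{-3/2}\big),\qquad\varphi(v):=\EE\big[\overline{Y(L-v)}\,D_vF\big].\]
Since $y$ exceeds every power of $L$, the errors are negligible when summed over $p>y$. It remains to show that
\begin{equation}\label{eq:primesum}
\sum_{y<p\le x}\frac{|f(p)|^2\log p}p\varphi(\log p)=\theta\int_\ell^L\varphi(v)\,dv+O(1).
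\end{equation}
Cut $(\ell,L]$ into blocks of equal length $\eta\le1$. By (a), the primes with $\log p$ in a given block have total weight $\theta\eta+O_D(\ell^{-D})$. Orthogonality gives
\[ \EE[|X(u')-X(u)|^2]\ll\eta^2+\sum_{u<\log n\le u'}\frac{|f(n)|^2}n\qquad(u\le u'\le u+\eta).\]
As $D_vF$ is linear in $\YY_v$, the squared oscillation of $\varphi$ on a block $I$ is at most $L^{O(1)}(\eta+\sum_{L-\log n\in I}|f(n)|^2/n)$. These bounds add up to $L^{O(1)}$. By Cauchy--Schwarz, the error in \eqref{eq:primesum} is $\ll L^{O(1)}(\eta^{1/2}+\eta^{-1}\ell^{-D})$. Take $\eta$ to be a large negative power of $L$, and then take $D$ large.
\end{proof}

We have $\|Y(L-v)\|_2\ll1$ for $v\le L/2$. Restoring the range $v<\ell$ and renaming $\varepsilon$, we obtain
\begin{equation}\label{eq:ibp}
\EE[\bar SF]=\EE[\Da F]+O\Big(L^{-1+\varepsilon}\Big(1+\|F\|_2+\sup_{v\le L/2}\|D_vF\|_2\Big)\Big).
\end{equation}

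\subsection{Moments: proof of Lemma \ref{lem:mom}}
The bound $\EE[U^k]\ll1$ is \eqref{eq:Umom} below. Apply Lemma \ref{lem:ibp} to $F=S(1+R)^{k-1}$. Here $D_vF$ is $Y(L-v)$ times a factor in $[0,k(1+R)^{k-1}]$. Also $\|\Ea\|_{2k}\le\|\Ea\|_{2\lceil k\rceil}\ll1$, because $k\theta<1$. By H\"older's inequality,
\[ \EE[R(1+R)^{k-1}]\ll1+\|U\|_k\|1+R\|_k^{k-1}+\|1+R\|_k^{k-1/2},\]
and so $\EE[R^k]\ll1$.

Since $\Da S=U$, \eqref{eq:ibp} gives $\EE[R-U]\ll L^{-1+\varepsilon}$. Wirsing's theorem gives $\EE[U]\to1$. Integrating \eqref{eq:deriv} from $L$ to $\infty$ shows that $\EE[U]$, and hence $\EE[R]$, is $1+O(L^{-1+\varepsilon})$.

For the last claim we follow \cite[Section 4.2]{GW1}. For $\Re z>0$,
\begin{equation}\label{eq:laplace}
\int_0^\infty X(u)e^{-zu}du=\frac{A(\frac12+z)}{\frac12+z}.
\end{equation}
Let $\omega_L$ be the image of the measure $\tau|Y(u)|^2du$ under $u\mapsto u/L$. By Plancherel's identity, its Laplace transform at $t>0$ is a deterministic multiple of $\int|\sigma+is|^{-2}m_\sigma(ds)$, where $\sigma=\frac12+\frac t{2L}$. The mean of this transform tends to $\Gamma(1+\theta)t^{-\theta}$. By \eqref{eq:chaos}, and since $\EE[m_\sigma(ds)]=ds$ controls the tails, the transform itself tends to $\Gamma(1+\theta)t^{-\theta}V_\infty$ in $L^1$. Every sequence of values of $L$ has a subsequence along which this holds almost surely for all rational $t$. The continuity theorem for Laplace transforms then gives $U=\omega_L([0,1])\to V_\infty$. \qed

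\subsection{Two identities: proof of Proposition \ref{prop:id}}
From the definitions, $\Da Y(u)=C(L-u)$ for $0\le u\le L$, and
\[ \Da S=U,\qquad\Da R=\bar SU,\qquad\Da U=J.\]
The formula that allows a second integration by parts is
\begin{equation}\label{eq:DJ}
\Da\bar J=\tau\int_0^L|C(v)|^2dv+\tau^2\int_0^L\!\!\int_0^LY(L-v)\overline{Y(u-v)}\,C(L-u)\,dv\,du=2Q.
\end{equation}
Next, $\Da C$ and $\Da\bar C$ are cross-correlations of $Y1_{[0,L]}$ with $C(L-\cdot)1_{[0,L]}$. By Plancherel's identity their norms in $L^2(\tau\,dv)$ are at most $(Q\sup M)^{1/2}$. So \eqref{eq:spec} gives $\Da Q\ll Q^{5/4}$, and therefore
\begin{equation}\label{eq:DO}
\Da\Omega\ll U^{1/2}\Omega^{5/4}.
\end{equation}

\begin{lem}\label{lem:three}
Fix $q\in(1,q_*)$. Let $a(R,U)$ and $b(R,U)$ be any tame real functions such that
\[ |a|+R|a_R|+U|a_U|+U\big(|b|+(R+U)|b_R|+U|b_U|\big)\ll U^{-1}+(R+U)^{q-1}.\]
Then
\begin{align}
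\label{eq:I}\EE[Ra-U(Ra)_R]&=\EE[\Re(SJ)a_U]+O(\Delta_L),\\
\label{eq:II}\EE[\Re(SJ)(b-Ub_R)]&=\EE[2Qb+|J|^2b_U]+O(\Delta_L),\\
\label{eq:III}\EE[\Omega(Ra-U(Ra)_R)]&\ll\EE\big[\Omega^{5/4}\sqrt{RU}\,(|a|+U|a_U|)\big]+\Delta_L.
\end{align}
\end{lem}
\begin{proof}
Apply \eqref{eq:ibp} to $F=Sa$, $F=\bar Jb$ and $F=S\Omega a$. By \eqref{eq:DJ},
\[ \Da(Sa)=U(Ra)_R+SJa_U,\qquad\Da(\bar Jb)=2Qb+\bar S\bar JUb_R+|J|^2b_U.\]
Taking real parts gives the main terms in \eqref{eq:I} and \eqref{eq:II}. For \eqref{eq:III} use also \eqref{eq:DO} and $|J|\le U^{3/2}\Omega^{1/2}$.

For the error terms, Cauchy--Schwarz gives $D_vU\ll U$, $D_v\bar J\ll U^{3/2}$ and $D_v\Omega\ll1$. Hence in all three cases
\[ |F|+|D_vF|\ll\big(|S|+|Y(L-v)|+\sqrt U\big)\big(U^{-1}+(R+U)^{q-1}\big).\]
We have $2q-1<1/\theta$. So for $v\le L/2$ the right-hand side has $L^2$ norm $O(L^\theta)$, by \eqref{eq:basic} and by Lemma \ref{lem:mom} applied at $L$ and at $L-v$.
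\end{proof}

By \eqref{eq:typeq}, the lemma applies to the functions in \eqref{eq:ab}. Combining \eqref{eq:I} and \eqref{eq:II} with \eqref{eq:stein} proves \eqref{eq:id1}. The choice $a=H'(U)$, $b=H''(U)$, together with \eqref{eq:deriv}, gives
\[ L\frac d{dL}\EE[H(U)]=\theta\EE[(R-U)H'(U)]=\theta\EE[2QH''(U)+|J|^2H'''(U)]+O(\Delta_L).\]
Keep $H$ fixed and integrate from $L$ to $\infty$. By Lemma \ref{lem:mom}, $\EE[H(U)]\to\EE[H(V_\infty)]$. This proves \eqref{eq:id2}. \qed

\subsection{The secondary term: proof of Proposition \ref{prop:edge}}
Write $\approx$ for equality up to $O(r(L)L^{-\delta})$ with some $\delta>0$. By Proposition \ref{prop:overlap} and H\"older's inequality, $\EE[|J|^2U^{-3}]$, $\EE[\Omega^{5/4}]$ and $\EE[\Omega^{3/2}]$ are all $\approx0$. Keep $h$ fixed, and put $\psi=\bar h''$ and $g(L)=\EE[Q\psi(U)]$. By Proposition \ref{prop:id},
\begin{equation}\label{eq:edge}
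\EE[h(R)]-\EE[\bar h(V_\infty)]\approx2\EE[Qb]-2\theta\int_L^\infty g(u)\frac{du}u.
\end{equation}

We start with the first term. If $s$ is uniform on $[0,1]$ and $\xi''$ is a further independent standard exponential variable, then $s(\xi'+\xi'')$ is standard exponential. So for fixed $U$, \eqref{eq:ab} gives
\[ \EE[b(U\xi'',U)]=\EE[\xi h''(U(\xi+\xi'))]=\frac12\int_0^\infty w^2e^{-w}h''(Uw)\,dw=\frac12\psi(U).\]
Let $\tilde a$ be defined like $a$ in \eqref{eq:ab}, with $k(\cdot,U):=U^2b(\cdot,U)$ in place of $h$. Then $R\tilde a-U(R\tilde a)_R=U^2(b-\psi/2)$. Since $|k|+U|k_U|\ll1$, the argument for \eqref{eq:type0} gives $|\tilde a|+U|\tilde a_U|\ll1/(R+U)$ and $R\tilde a_R\ll1/U$. Hence \eqref{eq:III} yields $2\EE[Qb]\approx g(L)$.

For the second term we find a differential equation for $g$. By \eqref{eq:deriv},
\[ Lg'(L)=-(1+2\theta)g(L)+2\theta\EE[\Re(SJ)\psi(U)]+\theta\EE[Q(R-U)\psi'(U)].\]
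The first expectation is $\approx2g(L)$, by \eqref{eq:II} with $b=\psi$. By \eqref{eq:III} with $a=U^2\psi'(U)$, the second is
\[ \ll\EE[\Omega^{3/2}]^{1/2}\,\EE[\Omega R/U]^{1/2}+\Delta_L.\]
Taking $a=1/U$ in \eqref{eq:III} gives $\EE[\Omega R/U]\ll r(L)+r(L)^{1/2}\EE[\Omega R/U]^{1/2}$, so that $\EE[\Omega R/U]\ll r(L)$. Thus the second expectation is $\approx0$, and $Lg'(L)\approx-(1-2\theta)g(L)$. Since $g$ tends to $0$ at infinity,
\[ \int_L^\infty g(u)\frac{du}u\approx\frac{g(L)}{1-2\theta}.\]
Inserting both evaluations in \eqref{eq:edge} completes the proof. \qed

\subsection{Smoothing: proof of Lemma \ref{lem:smooth}}
Write $S=S'+S''$, where $S''$ is the contribution of the primes $n\in(x/2,x]$. Then $S'$ and $S''$ are independent, and $\varsigma^2:=\EE[|S''|^2]\asymp L^{-\theta}$. The coefficients $c_p$ of $S''/\varsigma$ are $\ll(L/x)^{1/2}$, and $\gg x/L$ of them have this order. The Bessel function $J_0$ satisfies $|J_0(t)|\le(1+t^2)^{-c'}$ for some $c'>0$. Hence the characteristic function $\prod_pJ_0(|c_p\zeta|)$ of $S''/\varsigma$ is $\ll(1+|\zeta|)^{-3}$. It also equals $e^{-|\zeta|^2/4}+O(|\zeta|^4L/x)$. Fourier inversion, with Chebyshev's inequality for the tails, shows that $\dTV(S'',\varsigma G)$ is at most a negative power of $x$. Therefore
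\[ \EE[\phi(S)]=\EE[\phi_1(S')]+O(1/L),\qquad\phi_1(z):=\EE[\phi(z+\varsigma G)],\]
and $\phi_1$ has Lipschitz constant $O(L^{\theta/2})$.

Let $t\in[0,2\pi]$. Replacing $\alpha(n)$ by $\alpha(n)n^{it/L}$ preserves the law of $S'$. Since $n^{it/L}-e^{it}\ll\log(x/n)/L$, the new sum differs from $e^{it}S'$ by $O(1/L)$ in $L^2$. Averaging over $t$, we may replace $\phi$ by its rotational average $\phi^\circ$, at a cost of $O(L^{-1+\theta/2})$. At the same cost we may then replace $\phi^\circ(z)$ by
\[ h(|z|^2):=\EE[\phi^\circ(z+\sqrt\eta\,G)],\qquad\eta:=L^{-2/\kappa}.\]
The $j$-th derivative of $h$ is bounded in terms of the $2j$-th derivative of the even function $t\mapsto h(t^2)$, so it is $O(\eta^{-j})$. Thus $h$ has type $0$.

On the other side,
\[ \EE[\bar h(V_\infty)]=\EE[\phi(\sqrt{V_\infty+\eta}\,G)]=\EE[\phi(\sqrt{V_\infty}\,G)]+O\big(\EE[(1+V_\infty/\eta)^{-1}]\big).\]
To bound the error, apply \eqref{eq:id2} to the test function $e^{-L^2R}$. With \eqref{eq:basic} and \eqref{eq:overlap} this gives $\EE[(1+L^2V_\infty)^{-1}]\ll r(L)$ for all large $L$. Replacing $L$ by $L^{1/\kappa}$ shows that the error above is $O(1/L)$. \qed

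\section{The mean overlap}\label{sec:overlap}
\subsection{Comparison with a Gaussian field}
Choose $p_0$ so that the Euler factors of $A(\frac12+z)$ at $p>p_0$ lie within $\frac12$ of $1$ for $\Re z\ge0$. Write $A(\frac12+z)=A^\flat(z)A^\sharp(z)$, where $A^\flat$ is the product over $p\le p_0$. With $G_p$ independent standard complex Gaussians, let
\[ \Ga(z):=2\Re\sum_{p>p_0}\frac{f(p)G_p}{p^{1/2+z}}\qquad(\Re z>0).\]
We consider finite products of the form
\[ F(\varphi)=\prod_i\Big(\int e^{\mu_i\varphi}d\lambda_i\Big)^{\gamma_i},\]
where $\mu_i\in[1,2]$, $\gamma_i\in\RR$, and each $\lambda_i$ is a nonzero finite measure on a vertical line in $\Re z>0$. Point masses are allowed.

\begin{lem}\label{lem:compare}
The following hold, with constants depending only on $f$ and the $\gamma_i$.
\begin{itemize}
\item[(i)] $\EE[F(\log|A^\sharp|^2)]\asymp\EE[F(\Ga)]$.
\item[(ii)] Let $\varphi_0,\varphi_1$ be continuous centred Gaussian fields of bounded variance on the disjoint union of the supports of the $\lambda_i$. If their covariances differ by at most $D$, then $\EE[F(\varphi_1)]=e^{O(D)}\EE[F(\varphi_0)]$.
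\end{itemize}
\end{lem}
\begin{proof}
For $j\le3$, the $j$-th derivative of $F$ at $\varphi$ in the direction $\psi$ is $F(\varphi)\int\psi^{\otimes j}d\Lambda_j$. Here $\Lambda_j$ is a fixed linear combination of products and diagonal images of the probability measures proportional to $e^{\mu_i\varphi}d\lambda_i$. In particular $\Lambda_j$ has total variation $O(1)$. Take the fields in (ii) to be independent and put $\varphi_t=\sqrt{1-t}\,\varphi_0+\sqrt t\,\varphi_1$. Gaussian integration by parts, as in Kahane's inequality \cite{Kahane}, gives $\frac d{dt}\EE[F(\varphi_t)]\ll D\,\EE[F(\varphi_t)]$. This proves (ii).

Let $\psi_p$ be the contribution of $p$ to either of the fields in (i). In both cases $\psi_p$ has mean zero, and $\sqrt p\,\|\psi_p\|_\infty$ is bounded or has Gaussian tails. The two covariances agree up to $O(p^{-3/2})$. By Taylor's formula, the two values of $\EE[F(\varphi+\psi_p)]$ have ratio $\exp(O(p^{-3/2}))$, uniformly in $\varphi$. Replacing the primes one by one proves (i) for the fields truncated at $p\le y$.

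As $y\to\infty$, each integral in $F$ converges in $L^1$. On the lines in question, the exponentials of the truncated fields have bounded moments of every real order. By Jensen's inequality the same is true of the integrals. So $F$ is uniformly integrable and we may pass to the limit.
\end{proof}

On the line $\Re z=1/L$ the field $\Ga$ is stationary, with covariance
\[ K(t)=2\sum_{p>p_0}\frac{|f(p)|^2}{p^{1+2/L}}\cos(t\log p).\]
By (a) and partial summation we have, uniformly in $L\ge1$,
\begin{equation}\label{eq:K}
K(t)=2\theta\log\min(L,|t|^{-1})+O(1)\quad(|t|\le2),\qquad|K(t)|\le\varepsilon\log|t|+O_\varepsilon(1)\quad(|t|\ge1).
\end{equation}
For the second bound, estimate the primes with $\log p\le|t|^{\varepsilon/2}$ trivially and use (a) with large $D$ for the rest. Put
\[ m(ds):=e^{\Ga(1/L+is)-K(0)/2}ds,\qquad\lambda(ds):=\frac{ds}{1+s^2}.\]
On a unit interval, $K$ is within $O(1)$ of the covariance of a martingale approximation to the chaos in Lemma \ref{lem:gmc}. By that lemma, Jensen's inequality and Lemma \ref{lem:compare}(ii),
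\begin{equation}\label{eq:gmc}
\EE[m(I)^\gamma]\ll1\qquad(\gamma<1/\theta),
\end{equation}
uniformly in $L\ge1$, for intervals $I$ of any fixed length at most $1$.

The factor $A^\flat$ is bounded, but it may vanish. The next lemma deals with its zeros.

\begin{lem}\label{lem:zeros}
There are constants $\rho_0\in(0,\frac12)$ and $N_0\in\NN$ with the following property. Let $s_0\in\RR$ and $0<\rho\le\rho_0$, and cut $[s_0+\rho,s_0+2\rho]$ into $N_0$ equal pieces. For every realisation of $\alpha$, on one of the pieces we have
\[ |A^\flat(\eta+is)|\gg|A^\flat(\eta'+is_0)|+\rho^{N_0}\qquad\text{for all }\eta,\eta'\in[0,\rho].\]
\end{lem}
\begin{proof}
As $\alpha$ and $s_0$ vary, the functions $A^\flat(\cdot+is_0)$ form a compact family of analytic functions on a fixed disc about $0$, by (b). None of them is identically zero. By Jensen's formula and Harnack's inequality, $|A^\flat(z)|\asymp\prod_i|z-z_i|$ on a disc of fixed radius about $is_0$, with $O(1)$ points $z_i$. If $N_0$ is large, some piece is at distance at least $\rho/N_0$ from every $\Im z_i$. On that piece $|\eta+is-z_i|\gg|\eta'+is_0-z_i|+\rho$ for each $i$.
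\end{proof}

\subsection{Removing the sharp cut-off}
For $j\in\NN$ let $X_j(u)=X(u)e^{-ju/L}$, and put
\[ \Ua_j:=L^{-\theta}\int_0^\infty|X_j(u)|^2du,\qquad\Qa_j:=L^{-1-2\theta}\int_\RR|\widehat{X_j}(s)|^4ds.\]
By \eqref{eq:spec}, $Q$ is a constant multiple of the second expression with $X1_{[0,L]}$ in place of $X_j$. So Lemma \ref{lem:riesz} gives the last two of the bounds
\begin{equation}\label{eq:cut}
U\ll\Ua_1,\qquad Q\ll\Qa_1,\qquad\Qa_j\ll Q+e^{-4j}\Qa_1,
\end{equation}
and the first is trivial. Write $\beta_j(s)=|A^\flat(j/L+is)|^2$. For $j\le\sqrt L$, \eqref{eq:laplace} gives
\begin{equation}\label{eq:UQ}
\Ua_j\asymp L^{-\theta}\int\beta_j(s)|A^\sharp(\tfrac jL+is)|^2\lambda(ds),\qquad\Qa_j\asymp L^{-1-2\theta}\int\beta_j(s)^2|A^\sharp(\tfrac jL+is)|^4\frac{ds}{(1+s^2)^2}.
\end{equation}
Minkowski's inequality over unit intervals, Lemma \ref{lem:compare}(i) and \eqref{eq:gmc} now show that
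\begin{equation}\label{eq:Umom}
\EE[U^k]\ll\EE[\Ua_1^k]\ll1\qquad(1\le k<1/\theta).
\end{equation}

\begin{lem}\label{lem:laplace}
Let $\gamma\le0$ and $\gamma<q_*-2$. Then
\[ \EE[\Qa_1\Ua_1\Ua_j^{\gamma-1}]\ll j^{O(1)}r(L)\quad(j\ge1),\qquad\EE[\Qa_j\Ua_1^\gamma]\gg j^{-O(1)}r(L)\quad(j\le\sqrt L).\]
\end{lem}

\begin{proof}[Proof of \eqref{eq:overlap}, assuming Lemma \ref{lem:laplace}]
Take $\gamma=q-2$, so that $\Omega U^q=QU^\gamma$. Since $\Ua_j\gg L^{-\theta}/j$, there is a least $j$ with $\Ua_{j+1}\ge\Ua_j/e$. We always have $\Ua_{j+1}\le O(U)+e^{-2}\Ua_j$. So for this $j$ we have $U\gg\Ua_j$, and by minimality $\Ua_j\le e^{1-j}\Ua_1$. Hence
\[ U^\gamma\ll\sum_{j\ge1}e^{-j}\,\Ua_1\Ua_j^{\gamma-1},\]
which gives the upper bound. In the other direction, \eqref{eq:cut} gives
\[ j^{-O(1)}r(L)\ll\EE[\Qa_j\Ua_1^\gamma]\ll\EE[QU^\gamma]+e^{-4j}r(L).\]
The lower bound follows on taking $j$ to be a large constant.
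\end{proof}

\subsection{Proof of Lemma \ref{lem:laplace}}
For $j>\sqrt L$ the upper bound is trivial, since $\Ua_j\gg L^{-\theta}/j$ and $\EE[\Qa_1\Ua_1]\ll L^{O(1)}$. So let $j\le\sqrt L$, and condition on $A^\flat$. Let $B$ be a standard Brownian motion, and put
\begin{equation}\label{eq:Z}
Z_u:=\sqrt{2\theta}B_u+(3\theta-1)u,\qquad\varrho(n):=e^{(1-2\theta)n}r(e^n).
\end{equation}
The drift of $Z$ changes sign at $\theta=\frac13$, and this causes the transition in $r$.

\paragraph{Step 1: change of measure.}
By Lemma \ref{lem:zeros} with $\rho=j/L$, we have $\beta_1(s)\ll\sum_t\beta_j(s+t)$, where $t$ runs over $N_0$ fixed points of $[j/L,2j/L]$. Hence
\[ \Ua_1\ll L^{-\theta}\sum_t\int\beta_j(s)|A^\sharp(\tfrac1L+i(s-t))|^2\lambda(ds).\]
Insert this and \eqref{eq:UQ} in $\EE[\Qa_1\Ua_1\Ua_j^{\gamma-1}]$, and pass to $\Ga$ by Lemma \ref{lem:compare}(i). Then replace $\Ga(j/L+is)$ and $\Ga(1/L+i(s-t))$ by $\Ga(1/L+is)$. The covariances change by
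\[ \ll\sum_pp^{-1-2/L}\min\big(1,j\log p/L\big)\ll\log(2j),\]
so by Lemma \ref{lem:compare}(ii) this costs a factor $O(j^{O(1)})$. Finally, $e^{2\Ga(1/L+is_0)}$ has mean $e^{2K(0)}\asymp L^{4\theta}$, and weighting by it shifts the field by $2K(\cdot-s_0)$. We arrive at
\begin{equation}\label{eq:tilt}
\EE[\Qa_1\Ua_1\Ua_j^{\gamma-1}]\ll j^{O(1)}L^{2\theta-1}\int\frac{\beta_1(s_0)^2\,\EE[\Wa^\gamma]}{(1+s_0^2)^2}\,ds_0,\qquad\Wa:=\int\frac{\beta_j(s)e^{2K(s-s_0)}}{1+s^2}\,m(ds).
\end{equation}
For the lower bound we use $\beta_1\ll1$, and the fact that $\beta_j\gg1$ on a subinterval of $[0,1]$ of length $\rho_0/N_0$. The same argument gives
\begin{equation}\label{eq:tilt2}
\EE[\Qa_j\Ua_1^\gamma]\gg j^{-O(1)}L^{2\theta-1}\inf_{0\le s_0\le1}\EE[\Wa_0^\gamma],
\end{equation}
where $\Wa_0$ is $\Wa$ without the factor $\beta_j$. If $\gamma=0$ then $\theta<\frac13$ and we are done. Assume from now on that $\gamma<0$.

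\paragraph{Step 2: the upper bound.}
Let $k_0=\lceil\log(1/\rho_0)\rceil$ and $n=\lfloor\log(L/j)\rfloor$. For $k_0\le k\le n$, let $I_k\subset[s_0+e^{-k},s_0+2e^{-k}]$ be the piece given by Lemma \ref{lem:zeros}. That lemma also gives an interval $I\subset[-10,10]$ of length $\rho_0/N_0$, at distance at least $2$ from $s_0$, on which $\beta_j\gg1$. By \eqref{eq:K} we have both
\begin{equation}\label{eq:Wlow}
\Wa\gg\frac{\beta_1(s_0)}{1+s_0^2}\sum_{k=k_0}^ne^{4\theta k}m(I_k)\qquad\text{and}\qquad\Wa\gg(2+|s_0|)^{-\varepsilon}m(I).
\end{equation}
Put $\gamma'=\max(\gamma,-1)$, which is still less than $q_*-2$. We bound $\Wa^{\gamma'}$ by the first inequality and $\Wa^{\gamma-\gamma'}$ by the second.

Now compare $\Ga$ with a new Gaussian field. On $I_k$ the new field is $\sqrt{2\theta}B_k+\Ga_k(e^k/L+ie^ks)$, and on $I$ it is $\Ga'(1/L+is)$, where $\Ga'$ and the $\Ga_k$ are independent copies of $\Ga$, independent of $B$. For $k<k'$, points of $I_k$ and $I_{k'}$ are at distance $\asymp e^{-k}$. So by \eqref{eq:K} the covariances differ by at most $\varepsilon\log(2+|s_0|)+O(1)$.

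For the new field, $e^{4\theta k}m(I_k)$ becomes $e^{Z_k}\zeta_k$. The $\zeta_k$ and $m(I)$ are independent of each other and of $B$, and have bounded negative moments by \eqref{eq:gmc}. By convexity and \eqref{eq:walk},
\[ \EE\Big[\Big(\sum_{k=k_0}^ne^{Z_k}\zeta_k\Big)^{\gamma'}\Big]\ll\EE\Big[\Big(\sum_{k=k_0}^ne^{Z_k}\Big)^{\gamma'}\Big]\ll\varrho(n-k_0)\ll j^{O(1)}\varrho(\log L).\]
Since $-1\le\gamma'<0$ and $\beta_1\ll1$, Lemma \ref{lem:compare}(ii) and \eqref{eq:Wlow} give
\[ \beta_1(s_0)^2\,\EE[\Wa^\gamma]\ll(1+s_0^2)^{1+O(\varepsilon)}j^{O(1)}\varrho(\log L).\]
As $L^{2\theta-1}\varrho(\log L)=r(L)$, the upper bound follows from \eqref{eq:tilt}.

\paragraph{Step 3: the lower bound.}
Let $s_0\in[0,1]$ and $n(t)=\log\min(L,|t|^{-1})$. By \eqref{eq:K}, $\Wa_0\ll(1+\Wa_1)(1+\Wa_2)$, where
\[ \Wa_1:=\int_{|t|\le1}e^{4\theta n(t)}m(s_0+dt),\qquad\Wa_2:=\int_{|t|>1}|t|^{-3/2}m(s_0+dt).\]
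Weighting by the density of $m$ at $s_0+t$, for $|t|>1$, multiplies $\Wa_1$ by a factor $\gg|t|^{-\varepsilon}$, again by \eqref{eq:K}. Hence $\EE[(1+\Wa_1)^\gamma\Wa_2]\ll\EE[(1+\Wa_1)^\gamma]$. Jensen's inequality under the measure weighted by $(1+\Wa_1)^\gamma$ now gives $\EE[\Wa_0^\gamma]\gg\EE[(1+\Wa_1)^\gamma]$.

For $t,t'\in[-1,1]$ we have $K(t-t')\ge2\theta\min(n(t),n(t'))-O(1)$, and the main term is the covariance of $\sqrt{2\theta}B_{n(t)}$. We remove the $O(1)$ by adding to $\Ga$ an independent Gaussian constant of bounded variance. This changes $\EE[(1+\Wa_1)^\gamma]$ by a bounded factor. Kahane's inequality for the convex function $(1+w)^\gamma$ then gives
\[ \EE[(1+\Wa_1)^\gamma]\gg\EE\Big[\Big(1+2\int_0^{\log L}e^{Z_u}du+2e^{Z_{\log L}}\Big)^\gamma\Big]\gg\varrho(\log L),\]
by \eqref{eq:walk}. With \eqref{eq:tilt2} this completes the proof. \qed

\subsection{Proof of \eqref{eq:small}}
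Let $\theta<\frac13$, let $\delta>0$ be small, and put
\[ \mu:=1+\delta,\qquad M_0:=L^{-1+3\theta/2}=r(L)L^{-\theta/2},\qquad\Lambda:=M_0^{-\delta}\int M^\mu d\nu.\]
We first show that
\begin{equation}\label{eq:Lambda}
\EE[Q\Lambda^\delta]\ll r(L)L^{-\delta^2\theta(1/2-\delta)}.
\end{equation}
By Lemma \ref{lem:riesz} and \eqref{eq:laplace},
\[ \Lambda\ll L^{-\delta\theta(1/2-\delta)}L^{-\mu^2\theta}\int|A^\sharp(\tfrac1L+is)|^{2\mu}\lambda(ds).\]
Let $\tilde m(ds)=e^{\mu\Ga(1/L+is)-\mu^2K(0)/2}ds$. By the change of measure in Step 1 above, it is enough to prove that
\[ \EE\Big[\Big(\int\frac{e^{2\mu K(s-s_0)}}{1+s^2}\tilde m(ds)\Big)^\delta\Big]\ll(2+|s_0|)^\varepsilon.\]
The range $|s-s_0|>1$ is handled by Jensen's inequality and \eqref{eq:K}. For $0\le k\le\log L$, compare $\Ga$ on $|s-s_0|\le e^{-k}$ with $\sqrt{2\theta}B_k$ plus an independent field, as in Step 2. Jensen's inequality, conditionally on $B_k$, gives
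\[ \EE\big[\tilde m([s_0-e^{-k},s_0+e^{-k}])^\delta\big]\ll e^{-k\delta(1+\mu^2\theta(1-\delta))}.\]
By subadditivity of $w\mapsto w^\delta$, the range $|s-s_0|\le1$ contributes $\ll\sum_ke^{k\delta(4\mu\theta-1-\mu^2\theta(1-\delta))}$. This is bounded for small $\delta$, because $3\theta<1$. So \eqref{eq:Lambda} holds.

Let $U'=\int_{M>M_0}M\,d\nu$, so that $U'\le\min(U,\Lambda)$. Splitting the integrals in \eqref{eq:spec} at $M=M_0$ gives
\[ |J|\le M_0^{1/2}U+(2QU')^{1/2},\qquad2Q\le M_0U+\theta UU'.\]
Both $\Omega^2$ and $|J|^2U^{-3}$ are also at most $\Omega$. Therefore
\[ \Omega^2+|J|^2U^{-3}\ll\min(\Omega,M_0/U)+\Omega U'/U\le(M_0\Omega/U)^{1/2}+\Omega(\Lambda/U)^{\delta/2}.\]
By Cauchy--Schwarz, the expectation of the right-hand side is at most
\[ M_0^{1/2}\EE[\Omega U^{-1}]^{1/2}+\EE[Q\Lambda^\delta]^{1/2}\,\EE[\Omega U^{-2-\delta}]^{1/2}.\]
By \eqref{eq:overlap} and \eqref{eq:Lambda}, this is smaller than $r(L)$ by a power of $L$. \qed

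\appendix
\section{Standard results}
\subsection{Mean values and Fourier multipliers}
Let $k\in\NN$ and let $d_k$ be the $k$-fold divisor function. Under (a) and (b), \cite[Theorem 2.14]{MV} gives
\begin{equation}\label{eq:mean}
\sum_{n\le t}|f(n)|^2d_k(n)\ll t(\log2t)^{k\theta-1}\qquad(t\ge1).
\end{equation}
Orthogonality, Cauchy--Schwarz and the inequality $d_k(mn)\le d_k(m)d_k(n)$ give the well-known bound
\begin{equation}\label{eq:hyper}
\Big\|\sum_nc_n\alpha(n)\Big\|_{2k}^2\le\sum_n|c_n|^2d_k(n).
\end{equation}

\begin{lem}[M.~Riesz]\label{lem:riesz}
Let $1<k<\infty$, let $g\in L^1(\RR)$, and let $\psi$ have bounded variation. Then $\|\widehat{\psi g}\|_k\ll_k(\|\psi\|_\infty+\operatorname{Var}\psi)\|\widehat g\|_k$.
\end{lem}
For indicators of half-lines this is the boundedness of the Hilbert transform on $L^k$. The general case follows by integrating against $d\psi$.

\subsection{Results from probability theory}
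\begin{lem}[{\cite{Kahane}, \cite[Section 2.1]{RV}}]\label{lem:gmc}
Let $\theta\in(0,1)$. For the Gaussian multiplicative chaos on $\RR$ with covariance $2\theta\log_+(1/|s-s'|)$, the mass of a bounded interval has finite moments of every order $\gamma<1/\theta$, including negative orders.
\end{lem}
Kahane's inequality \cite[Theorem 2.1]{RV} is the following statement. If $\Phi$ is convex with at most polynomial growth and $\lambda$ is a finite measure, then $\EE[\Phi(\int e^{\varphi-\EE[\varphi^2]/2}d\lambda)]$ is nondecreasing in the covariance of the centred Gaussian field $\varphi$.

\begin{lem}[{\cite[Theorems 1 and 2]{PPS}}]\label{lem:pps}
Let $Z$ and $\varrho$ be as in \eqref{eq:Z}, and put $\mathcal I_n=\int_0^ne^{Z_u}du$. If $\gamma<0$ and $\gamma<q_*-2$, then
\[ \EE[\mathcal I_n^\gamma]\asymp\EE[(1+\mathcal I_n)^\gamma]\asymp\varrho(n)\qquad(n\ge1).\]
\end{lem}
Indeed, the Laplace exponent of $-Z$ is $\theta t^2-(3\theta-1)t$. Its minimum over $\RR$ is $-(3\theta-1)^2/(4\theta)$, attained at $t=2-q_*<-\gamma$. Cases (i), (ii) and (iii)(c) of the cited theorems give the orders $1$, $n^{-1/2}$ and $n^{-3/2}e^{-n(3\theta-1)^2/(4\theta)}$ for $\theta<\frac13$, $\theta=\frac13$ and $\theta>\frac13$ respectively. In each case this is $\varrho(n)$.

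We use the lemma in the form
\begin{equation}\label{eq:walk}
\EE\Big[\Big(\sum_{0\le k\le n}e^{Z_k}\Big)^\gamma\Big]\ll\varrho(n)\ll\EE\big[(1+\mathcal I_n+e^{Z_n})^\gamma\big].
\end{equation}
The first bound follows from Jensen's inequality, since $\EE[\mathcal I_n\mid(Z_k)_{k\in\NN}]\ll\sum_{0\le k\le n}e^{Z_k}$. For the second, note that $1+\mathcal I_{n+1}\ge\min(1,\mathcal I')(1+\mathcal I_n+e^{Z_n})$, where $\mathcal I'$ is a copy of $\mathcal I_1$ independent of $(Z_u)_{u\le n}$.

\end{document}
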